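\documentclass[11pt,leqno]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Golod--Shafarevich inequalities for the higher Betti numbers of graded algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Golod--Shafarevich inequality from relations to syzygies of every order. We show that the Betti numbers of a connected graded algebra of subexponential growth, minimally generated by $d$ elements of degree one, satisfy $b_2+\dots+b_n\geq 22^{-n}\binom{d}{n}$ for $2\leq n\leq d/2$. This is best possible up to the value of the constant $22$, and no bound on the degrees of the relations is assumed. For $n=3,4$, and for $n=5$ in the case of domains, $b_n$ alone is at least of order $d^n$. As an application, an Artin--Schelter regular algebra generated in degree one needs at most $19$ generators if it has dimension $5$, and at most $65$ if it is a domain of dimension $6$.
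\end{abstract}

\section{Introduction}

An algebra with many generators can only be small if it has many relations. Golod and Shafarevich \cite{GS} made this precise in their solution of the class field tower problem, and their inequality has since become a basic tool in group theory and ring theory (see the survey \cite{E}). Let us recall its graded form. Let $A$ be a connected graded algebra over a field $k$, minimally generated by $d\geq3$ elements of degree one, and put $b_i:=\dim_k\Tor_i^A(k,k)$. Thus $b_1=d$, the number $b_2$ counts the defining relations, $b_3$ counts the syzygies among them, and so on. If $A$ is finite dimensional, or more generally of subexponential growth, then $b_2\geq d^2/4$. The polynomial ring, with $b_2=\binom d2$, shows that the exponent is the right one.

For the polynomial ring we have $b_n=\binom dn$ for all $n$. So one is led to ask whether subexponential growth also forces of the order of $d^n$ syzygies in the first $n$ steps of the resolution. The proof of Golod and Shafarevich does extend to longer pieces of the resolution. It yields a sequence of alternating inequalities for the Hilbert series, which go back to Govorov \cite{Go} (see also \cite{Pi} and Chapter 2 of \cite{PP}). Evaluated near $1$, these give bounds such as $b_3\geq b_2-d$, which are still quadratic in $d$, and we know of no better general bound in the literature. The difficulty is that the relations may have arbitrarily large degrees, so that the terms of an alternating sum can cancel in an uncontrolled way. Stronger conclusions about growth are known for graded Lie algebras of finite global dimension \cite{FHT,W}.

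We have not seen the above question stated as a conjecture, but it is close to a familiar problem. An Artin--Schelter regular algebra \cite{AS} of dimension $m$ is expected to have the Hilbert series of a weighted polynomial ring in $m$ variables. Anick \cite{An1} proved the corresponding statement for monomial algebras of finite global dimension and polynomial growth. This would give $d\leq m$, which is known for $m\leq3$ by \cite{AS} and for domains with $m=4$ by \cite{LPWZ}. In dimension $5$ (see \cite{FV}) we are not aware of any earlier upper bound for $d$. Since a regular algebra has $b_{m-1}=d$, any superlinear lower bound for $b_{m-1}$ provides one.

Our main result is Theorem \ref{main}, an inequality that holds for every connected graded algebra with finite dimensional components. For $A$ as above, of exponential growth rate $\gamma$, it implies
\begin{equation*}
\frac{d}{n-1}\leq\max(\gamma,1)+4\,(b_2+\dots+b_n)^{1/n}\qquad\text{for all }n\geq2\ .
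\end{equation*}
This answers the question in the affirmative for every $n$ (Corollary \ref{subexp}). The denominator $n-1$ and the exponent $1/n$ are both optimal (Examples \ref{free} and \ref{poly}). The proof leaves the real line. A Taylor polynomial of the inverse Hilbert series must have a complex zero near the origin. Such a zero forces the Hilbert series to be large, hence the polynomial to be small along a real interval, and Chebyshev's theorem limits how small it can be. In section \ref{single} we compare consecutive terms of the resolution and isolate $b_3$, $b_4$ and, for domains, $b_5$ (Theorem \ref{individual}). The same comparison gives the bounds for regular algebras of dimension $5$ and $6$ (Corollary \ref{regular}).

Three limitations should be pointed out. First, for $n\geq6$, and for $n=5$ in the presence of zero divisors, we bound $b_n$ on its own only under an assumption on the degrees of the earlier syzygies (Proposition \ref{bounded}). Second, our bounds $19$ and $65$ for regular algebras are far from the expected values $5$ and $6$. Third, the grading is essential (Example \ref{ungraded}), and we make no claim about the cohomology of finite $p$-groups.

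\subsection{Acknowledgements}

Lemma \ref{euler} is the classical argument of Golod, Shafarevich and Govorov. When the inverse Hilbert series is a polynomial, its zeros are used to study growth by Stephenson and Zhang \cite{SZ} and by Weigel \cite{W}. Section \ref{mainsec} applies this idea to a Taylor polynomial. Lemmas \ref{first} and \ref{second} imitate the simplest of the inequalities of Eisenbud and Schreyer \cite{ES} for Betti tables over polynomial rings, namely those coming from a point and from a line.

\section{Truncated resolutions}\label{res}

Let $k$ be a field and let $A$ be an associative $k$-algebra such that
\begin{enumerate}[$(i)$]
\item $A=\bigoplus_{j\geq0}A_j$ is graded with $A_0=k$;
\item each $A_j$ is finite dimensional.
\end{enumerate}
We put $A_+:=\bigoplus_{j>0}A_j$ and $d:=\dim_kA_1$. Unless we say so, $A$ need not be generated by $A_1$. The Hilbert series of a graded module $M$ is $H_M(t):=\sum_j(\dim_kM_j)t^j$, and we abbreviate $H:=H_A$.

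\begin{df}
The growth rate of $A$ is $\gamma:=\limsup_j(\dim_kA_j)^{1/j}$. We say that $A$ has subexponential growth if $\gamma\leq1$, that is, if $H(t)<\infty$ for all $0<t<1$.
\end{df}

Finite dimensional algebras and algebras of finite Gelfand--Kirillov dimension have this property. So does every left noetherian $A$, by a theorem of Stephenson and Zhang \cite{SZ}.

For a power series $f=\sum f_jt^j$ we denote by $f^{<n}$, $f^{\leq n}$ and $f^{\geq n}$ the sum of the terms with $j$ in the indicated range. We write $f\ll g$ if $|f_j|\leq g_j$ for all $j$.

Let $\dots\to F_1\to F_0\to k\to0$ be the minimal graded free resolution of the left $A$-module $k$. Minimality means that $F_i$ maps into $A_+F_{i-1}$. A homogeneous basis of $F_i$ has $b_{ij}:=\dim_k\Tor_i^A(k,k)_j$ elements of degree $j$. We put
\begin{equation*}
B_i(t):=\sum_jb_{ij}t^j\ ,\qquad b_i:=\sum_jb_{ij}\in\mathbb{N}\cup\{\infty\}\ ,\qquad E_m:=\sum_{i=0}^m(-1)^iB_i\ .
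\end{equation*}
In particular $B_0=1$ and $b_{11}=d$. We have $B_1=dt$ exactly when $A_1$ generates $A$.

\begin{lem}\label{bar}
We have $B_i\ll(H-1)^i$. Hence $b_{ij}=0$ for $j<i$, and $B_i(t)<\infty$ for every $t>0$ with $H(t)<\infty$.
\end{lem}
\begin{proof}
The reduced bar complex exhibits $\Tor_i^A(k,k)$ as a graded subquotient of $A_+^{\otimes i}$.
\end{proof}

Let $\Omega_0:=k$, and for $i\geq1$ let $\Omega_i$ be the image of $F_i$ in $F_{i-1}$.

\begin{lem}\label{euler}
For every $m\geq0$ we have $HE_m=1+(-1)^mH_{\Omega_{m+1}}$ and $H_{\Omega_{m+1}}\ll HB_{m+1}$. In particular, if $t>0$ and $H(t)<\infty$ then
\begin{equation}\label{sandwich}
0\leq(-1)^m\left(E_m(t)-\frac1{H(t)}\right)\leq B_{m+1}(t)\ .
\end{equation}
\end{lem}
\begin{proof}
The exact sequence $0\to\Omega_{i+1}\to F_i\to\Omega_i\to0$ gives $HB_i=H_{\Omega_i}+H_{\Omega_{i+1}}$. The alternating sum of these identities over $0\leq i\leq m$ is the first assertion, and the identity for $i=m+1$ implies the second. Division by $H(t)$ gives \eqref{sandwich}.
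\end{proof}

We now truncate in the internal degree as well. For $n\geq2$ put
\begin{equation*}
P_n:=\sum_{i=0}^{n-1}(-1)^iB_i^{<n}\ ,\qquad T_n:=\sum_{i=1}^nB_i^{\geq n}\ .
\end{equation*}
So $P_n=1-dt+\cdots$ is a real polynomial of degree less than $n$. The series $T_n$ counts the basis elements of $F_1,\dots,F_n$ of degree at least $n$.

\begin{lem}\label{error}
We have $HP_n-1\ll HT_n$.
\end{lem}
\begin{proof}
Lemma \ref{euler} with $m=n-1$ gives
\begin{equation*}
HP_n-1=(-1)^{n-1}H_{\Omega_n}-H\sum_{i=1}^{n-1}(-1)^iB_i^{\geq n}
\end{equation*}
with $H_{\Omega_n}\ll HB_n$. It remains to note that $B_n=B_n^{\geq n}$ by Lemma \ref{bar}.
\end{proof}

\section{The main inequality}\label{mainsec}

We need two classical extremal properties of the Chebyshev polynomials (see Chapter 2 of \cite{R}). The second is only used in Proposition \ref{bounded}.

\begin{lem}\label{cheb}
Let $Q$ be a real polynomial of degree at most $n$, where $n\geq1$.
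\begin{enumerate}[$a)$]
\item If $Q$ is monic of degree $n$ and $a<b$, then $\max_{[a,b]}|Q|\geq2\left(\frac{b-a}4\right)^n$.
\item If $a>0$, then $|Q(0)|\leq6^n\max_{[a,2a]}|Q|$.
\end{enumerate}
\end{lem}

In $b)$ the optimal constant is the value at $3$ of the $n$th Chebyshev polynomial, which is at most $(3+\sqrt8)^n$.

\begin{thm}\label{main}
Let $n\geq2$ and let $\rho>0$ be such that $H(\rho)<\infty$. Then
\begin{equation*}
\frac{d\rho}{n-1}\leq1+4\,T_n(\rho)^{1/n}\ .
\end{equation*}
\end{thm}
\begin{proof}
We may assume $d\rho>n-1$. The number $\beta:=T_n(\rho)/\rho^n$ is finite by Lemma \ref{bar}. The series $T_n$ has nonnegative coefficients and no terms of degree below $n$, so $T_n(t)\leq\beta t^n$ for $0\leq t\leq\rho$. By Lemma \ref{error} we obtain
\begin{equation}\label{disc}
|H(z)P_n(z)-1|\leq\beta\,|z|^nH(|z|)\qquad\text{for all }z\in\mathbb{C}\text{ with }|z|\leq\rho\ .
\end{equation}

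\emph{Step 1.} We find a small zero of $P_n$. The polynomial
\begin{equation*}
u^{n-1}P_n(1/u)=u^{n-1}-du^{n-2}+\cdots
\end{equation*}
has $n-1$ complex roots, and their sum is $d$. One of them therefore has absolute value at least $d/(n-1)$. Its inverse $z_0$ is a zero of $P_n$, and $r:=|z_0|$ satisfies
\begin{equation*}
0<r\leq\frac{n-1}d<\rho\ .
\end{equation*}

\emph{Step 2.} We show that $P_n$ is small on the interval $[r,\rho]$. For $z=z_0$ the inequality \eqref{disc} reads $1\leq\beta r^nH(r)$. Since $H$ is increasing, for $r\leq t\leq\rho$ we get
\begin{equation*}
\frac1{H(t)}\leq\frac1{H(r)}\leq\beta r^n\leq\beta t^n\ .
\end{equation*}
Now we apply \eqref{disc} with $z=t$ and divide by $H(t)$. This gives
\begin{equation}\label{small}
|P_n(t)|\leq\frac1{H(t)}+\beta t^n\leq2\beta t^n\qquad(r\leq t\leq\rho)\ .
\end{equation}

\emph{Step 3.} The polynomial $Q(u):=u^nP_n(1/u)$ is monic of degree $n$, because $P_n(0)=1$. By \eqref{small} we have $|Q|\leq2\beta$ on $[1/\rho,1/r]$, and this interval contains $[1/\rho,d/(n-1)]$. Lemma \ref{cheb} $a)$ yields
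\begin{equation*}
\beta^{1/n}\geq\frac14\left(\frac d{n-1}-\frac1\rho\right)\ .
\end{equation*}
The theorem follows on multiplying by $4\rho$.
\end{proof}

Put $\beta_n:=T_n(1)\in\mathbb{N}\cup\{\infty\}$. Clearly $\beta_n\leq b_1+\dots+b_n$, and $\beta_n\leq b_2+\dots+b_n$ if $A_1$ generates $A$.

\begin{cor}\label{growth}
For every $n\geq2$ we have $\frac d{n-1}\leq\max(\gamma,1)+4\beta_n^{1/n}$.
\end{cor}
\begin{proof}
We may assume that $g:=\max(\gamma,1)$ is finite. For $0<\rho<1/g$ we have $H(\rho)<\infty$ and $T_n(\rho)\leq\beta_n\rho^n$. Divide the inequality of Theorem \ref{main} by $\rho$ and let $\rho$ tend to $1/g$.
\end{proof}

In particular, for fixed $n$, algebras with $d\to\infty$ and $\beta_n=o(d^n)$ have growth rate at least $(1-o(1))\,d/(n-1)$. For $n\geq3$ this criterion allows far more than $d^2/4$ relations.

\begin{cor}\label{subexp}
Assume that $A$ is generated by $A_1$ and has subexponential growth. Then
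\begin{equation*}
b_2+\dots+b_n\geq\beta_n\geq\left(\frac{d-n+1}{4(n-1)}\right)^n\qquad\text{for }2\leq n\leq d\ .
\end{equation*}
The right hand side is at least $22^{-n}\binom dn$ if $n\leq d/2$. It exceeds $e^{d/12}$ if $d\geq12$ and $n=\lfloor d/12\rfloor+1$.
\end{cor}
\begin{proof}
The displayed inequality is Corollary \ref{growth} with $\gamma\leq1$. If $n\leq d/2$ then its right hand side is at least $(d/8n)^n$, whereas $\binom dn\leq(ed/n)^n$ and $8e<22$. If $n=\lfloor d/12\rfloor+1$ then $d/(n-1)\geq12$ and $n>d/12$, so the right hand side is at least $(11/4)^n>e^{d/12}$.
\end{proof}

\subsection{Sharpness}

\begin{exm}\label{free}
Let $A$ be the tensor product of $n-1$ free algebras, each on $m\geq1$ generators of degree one. Then $d=(n-1)m$ and $H=(1-mt)^{-(n-1)}$. The K\"unneth formula gives $B_i=\binom{n-1}im^it^i$, whence $T_n=0$. As $\gamma=m=d/(n-1)$, equality holds in Corollary \ref{growth}.
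\end{exm}

\begin{exm}\label{poly}
The polynomial ring in $d$ variables has $\beta_n=\binom dn$ and $b_2+\dots+b_n\leq n\binom dn$ for $n\leq d/2$. So Corollary \ref{subexp} is optimal up to a factor $C^n$ with an absolute constant $C$. The exterior algebra, with $\beta_n=b_n=\binom{d+n-1}n$, shows the same among finite dimensional algebras.
\end{exm}

The inequality $b_2\geq d^2/4$ is also valid for ungraded local algebras. Corollary \ref{growth} has no such extension.

\begin{exm}\label{ungraded}
For every $m\geq1$ there is an algebra with augmentation ideal $\mathfrak{m}$ such that
\begin{equation*}
\dim_k\mathfrak{m}/\mathfrak{m}^2=m+2\ ,\quad b_2\leq m^2\ ,\quad b_3=0\ ,\quad\limsup_j\,(\dim_k\mathfrak{m}^j/\mathfrak{m}^{j+1})^{1/j}\leq1+\sqrt{1+2m}\ .
\end{equation*}
For large $m$ this contradicts the $\mathfrak{m}$-adic analogue of Corollary \ref{growth} with $n=3$.
\end{exm}
\begin{proof}
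Take an odd integer $N>m^2$. Choose distinct words $w_{pq}$ ($1\leq p,q\leq m$) among the words $y^2z^syz^{N-s}$ with $1\leq s<N$. No nonempty proper suffix of one of these is a prefix of one of these, since they end in $z$ and contain $y^2$ only at the start. Consider
\begin{equation*}
k\langle y,z,x_1,\dots,x_m\rangle/(w_{pq}-x_px_q\mid1\leq p,q\leq m)\ .
\end{equation*}
The relations are homogeneous if $y,z$ have degree $1$ and each $x_p$ has degree $(N+3)/2$. In a degree-lexicographic order with $y$ as the largest letter their leading words are the $w_{pq}$. These have no overlaps, so the relations form a Gr\"obner basis and Anick's resolution \cite{An2} has length $2$, with $m^2$ basis elements in the last term. Hence $b_2\leq m^2$ and $b_3=0$.

The relations have no linear terms, so $\dim_k\mathfrak{m}/\mathfrak{m}^2=m+2$. Since $x_px_q\in\mathfrak{m}^3$, the space $\mathfrak{m}^j/\mathfrak{m}^{j+1}$ is spanned by the words of length $j$ with no two consecutive letters from $\{x_1,\dots,x_m\}$. Their number $c_j$ satisfies $c_j=2c_{j-1}+2mc_{j-2}$, which gives the bound on the growth.
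\end{proof}

\section{The case of a single Betti number}\label{single}

Throughout this section $A$ has subexponential growth. By Theorem \ref{main}, to bound $b_n$ from below it suffices to bound $T_n(\rho)$ from above in terms of $b_n$ at one fixed $\rho<1$.

\subsection{Consecutive terms of the resolution}

Let $F_i^{\leq j}$ be the direct summand of $F_i$ generated by the basis elements of degree at most $j$, and let $N_i(j):=\sum_{m\leq j}b_{im}$ be its rank. For $i\geq1$ minimality shows that the differential maps $F_i^{\leq j}$ into $F_{i-1}^{\leq j-1}$. The kernel is $K_{ij}:=\Omega_{i+1}\cap F_i^{\leq j}$. Comparing Hilbert series we find
\begin{equation}\label{kernel}
B_i^{\leq j}(t)\leq B_{i-1}^{\leq j-1}(t)+\frac{H_{K_{ij}}(t)}{H(t)}\qquad(0<t<1)\ .
\end{equation}
We shall sum such inequalities over $j$. Since $b_{im}=0$ for $m<i$, interchanging the order of summation gives, for $0<s<1$ and $0<\tau\leq1$,
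\begin{equation}\label{abel}
\sum_{j\geq i}(1-s)s^jB_i^{\leq j}(\tau)=B_i(s\tau)\ ,\qquad\sum_{j\geq i}(1-s)s^jB_{i-1}^{\leq j-1}(\tau)=sB_{i-1}(s\tau)\ .
\end{equation}

\begin{lem}\label{first}
For all $i\geq1$ and all $j$ we have
\begin{equation}\label{count}
N_i(j)\leq N_{i-1}(j-1)+b_{i+1}\ .
\end{equation}
Consequently $B_i(t)\leq tB_{i-1}(t)+b_{i+1}t^i$ for $0<t<1$.
\end{lem}
\begin{proof}
For $0<t<1$ we have $H_{K_{ij}}(t)\leq H_{\Omega_{i+1}}(t)\leq b_{i+1}H(t)$. So \eqref{count} follows from \eqref{kernel} as $t\to1$. For the second assertion, multiply \eqref{count} by $(1-t)t^j$, sum over $j\geq i$, and use \eqref{abel} with $s=t$ and $\tau=1$.
\end{proof}

For domains we can go one step further. The reason is that a submodule of small rank in a free module has a small Hilbert series on the whole interval $(0,1)$.

\begin{lem}\label{rank}
Assume that $A$ is a domain. Let $F$ be a graded free module with a finite or infinite basis $v_1,v_2,\dots$ of degrees $0\leq e_1\leq e_2\leq\cdots$, finitely many in each degree. Let $M\subseteq F$ be a graded submodule and $r\geq0$ an integer with $H_M(t)\leq rH(t)$ for all $0<t<1$. Then
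\begin{equation*}
H_M(t)\leq H(t)\sum_{m\leq r}t^{e_m}\qquad(0<t<1)\ .
\end{equation*}
\end{lem}
\begin{proof}
Let $I_m$ be the graded left ideal formed by the coefficients of $v_m$ in the elements of $M\cap(Av_1+\dots+Av_m)$. Then $H_M=\sum_mt^{e_m}H_{I_m}$. If $I_m$ contains a homogeneous element $a\neq0$ then it contains the free module $Aa$, so that
\begin{equation*}
t^{\deg a}H(t)\leq H_{I_m}(t)\leq H(t)\ .
\end{equation*}
Letting $t\to1$ in the lower bound, we see that at most $r$ of the $I_m$ are nonzero. The upper bound then gives the claim.
\end{proof}

\begin{lem}\label{second}
If $A$ is a domain then $B_i(t)\leq4tB_{i-1}(t)+b_{i+2}t^i$ for all $i\geq1$ and $0<t<1/2$.
\end{lem}
\begin{proof}
We may assume that $b:=b_{i+2}$ is finite. Let $e_1\leq e_2\leq\cdots$ and $f_1\leq f_2\leq\cdots$ be the degrees of the basis elements of $F_{i+1}$ and of $F_i$, respectively. All the $e_m$ are at least $i+1$. Suppose that $m\geq1$ and that $e_{m+b}$ exists. Then \eqref{count}, applied with $i+1$ in place of $i$, gives
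\begin{equation*}
N_i(e_{m+b}-1)\geq N_{i+1}(e_{m+b})-b\geq m\ .
\end{equation*}
Hence $f_m$ exists and $e_{m+b}\geq f_m+1$.

Fix $j$ and let $M\subseteq F_{i+1}$ be the preimage of $K_{ij}$. The exact sequence $0\to\Omega_{i+2}\to M\to K_{ij}\to0$ shows that $H_M\leq(b+N_i(j))H$ on $(0,1)$. By Lemma \ref{rank} we obtain, for $0<\tau<1$,
\begin{equation*}
\frac{H_{K_{ij}}(\tau)}{H(\tau)}\leq\frac{H_M(\tau)}{H(\tau)}\leq\sum_{m\leq b+N_i(j)}\tau^{e_m}\leq b\tau^{i+1}+\sum_{m\leq N_i(j)}\tau^{f_m+1}=b\tau^{i+1}+\tau B_i^{\leq j}(\tau)\ .
\end{equation*}
We insert this into \eqref{kernel} with $\tau=1/2$ and get
\begin{equation*}
B_i^{\leq j}(1/2)\leq2B_{i-1}^{\leq j-1}(1/2)+2^{-i}b\ .
\end{equation*}
Finally put $s:=2t$, multiply by $(1-s)s^j$, and sum over $j\geq i$ using \eqref{abel}.
\end{proof}

\subsection{The third, fourth and fifth Betti numbers}

In this subsection and the next we assume in addition that $A_1$ generates $A$, so that $B_1=dt$. We record two consequences of \eqref{sandwich}. The case $m=3$ gives $E_3(t)\leq1$, that is,
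\begin{equation}\label{upper}
B_2(t)\leq dt+B_3(t)\qquad(0<t<1)\ .
\end{equation}
If $d\geq3$, the case $m=2$ gives $B_2(2/d)\geq1$. Since $B_2(t)/t^2$ is nondecreasing, it follows that
\begin{equation}\label{lower}
B_2(t)\geq\frac{d^2t^2}4\qquad(2/d\leq t<1)\ .
\end{equation}

\begin{thm}\label{individual}
Let $A$ be generated by $A_1$ and of subexponential growth.
\begin{enumerate}[$a)$]
\item If $d\geq6$ then $b_3\geq d^3/56$.
\item If $d\geq6$ then $b_4\geq\left(\frac{d-6}{21}\right)^4-3d$.
\item If $d\geq32$ and $A$ is a domain then $b_5\geq\left(\frac{d-32}{50}\right)^5-46d$.
\end{enumerate}
\end{thm}
\begin{proof}
In each part we may assume that the Betti number in question is finite. All the values $B_i(t)$ below are finite by Lemma \ref{bar}.

$a)$ By \eqref{lower} and \eqref{sandwich}, for $2/d\leq t<1$ we have
\begin{equation*}
\left(1-\frac{dt}2\right)^2\leq E_2(t)\leq\frac1{H(t)}+B_3(t)\leq\frac1{1+dt}+b_3t^3\ .
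\end{equation*}
As $t$ increases to $6/d$ this becomes $4\leq\frac17+216\,b_3/d^3$.

$b)$ We evaluate all series at $t=1/2$. Lemma \ref{first} gives $B_3\leq B_2/2+b_4/8$. Together with \eqref{upper} this yields the first two of the estimates
\begin{equation*}
B_2\leq d+\frac{b_4}4\ ,\qquad B_3\leq\frac d2+\frac{b_4}4\ ,\qquad B_4\leq\frac{b_4}{16}\ ,
\end{equation*}
and the third follows from Lemma \ref{bar}. Since $T_4\leq B_2+B_3+B_4$, Theorem \ref{main} implies
\begin{equation*}
\left(\frac{d-6}{24}\right)^4\leq T_4(1/2)\leq\frac{3d}2+\frac{9b_4}{16}\ .
\end{equation*}
The claim follows because $\frac9{16}\cdot24^4<21^4$ and $\frac{16}9\cdot\frac32<3$.

$c)$ This time we evaluate at $t=1/8$. Lemma \ref{second} gives $B_3\leq B_2/2+b_5/512$, and Lemma \ref{first} gives $B_4\leq B_3/8+b_5/4096$. Using \eqref{upper} as before we obtain
\begin{equation*}
B_2\leq\frac d4+\frac{b_5}{256}\ ,\quad B_3\leq\frac d8+\frac{b_5}{256}\ ,\quad B_4\leq\frac d{64}+\frac{3b_5}{4096}\ ,\quad B_5\leq\frac{b_5}{32768}\ .
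\end{equation*}
The coefficients of $b_5$ add up to $281/32768<1/116$. Hence Theorem \ref{main} implies
\begin{equation*}
\left(\frac{d-32}{128}\right)^5\leq T_5(1/8)\leq\frac{25d}{64}+\frac{b_5}{116}\ .
\end{equation*}
It remains to note that $(128/50)^5<116$ and $116\cdot\frac{25}{64}<46$.
\end{proof}

\begin{rem}
Let $L=\bigoplus_{j\geq1}L_j$ be a finite dimensional graded Lie algebra generated by $L_1$. Its enveloping algebra is a domain of polynomial growth, with $b_i=\dim_kH_i(L,k)$. So Corollary \ref{subexp} and all three parts of Theorem \ref{individual} apply to the homology of $L$, with constants independent of the nilpotency class. By Nomizu's theorem \cite{N}, which identifies the real cohomology of a compact nilmanifold with that of its Lie algebra, they also apply to compact quotients of Carnot groups by lattices.
\end{rem}

\subsection{Artin--Schelter regular algebras}

When the Betti number is only linear in $d$, one gets better numerical results by using \eqref{lower} in place of Theorem \ref{main}.

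\begin{pro}\label{linear}
Let $A$ be generated by $A_1$ and of subexponential growth. If $b_4\leq d$ then $d\leq19$. If $A$ is a domain and $b_5\leq d$ then $d\leq65$.
\end{pro}
\begin{proof}
We may assume $d\geq16$. By \eqref{upper} and Lemma \ref{first} we have $(1-t)B_2(t)\leq dt+b_4t^3$. At $t=2/5$ this and \eqref{lower} give $3d^2\leq50d+8b_4$. So $b_4\leq d$ implies $d\leq58/3$.

For a domain, \eqref{upper} and Lemma \ref{second} give $(1-4t)B_2(t)\leq dt+b_5t^3$. At $t=1/8$ this and \eqref{lower} give $d^2\leq64d+b_5$. So $b_5\leq d$ implies $d\leq65$.
\end{proof}

This applies in particular to algebras of global dimension at most $3$ and to domains of global dimension at most $4$. Duality gains two more dimensions. Recall that $A$ is \emph{Artin--Schelter regular of dimension $m$} if it has global dimension $m$ and finite Gelfand--Kirillov dimension, and $\Ext^i_A(k,A)$ is zero for $i\neq m$ and one dimensional for $i=m$. In this case the $F_i$ are finitely generated, and their duals form a minimal resolution of a shift of the right module $k$ (see section 3 of \cite{SZ}). Therefore $b_{m-i}=b_i$ for all $i$.

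\begin{cor}\label{regular}
Let $A$ be an Artin--Schelter regular algebra generated by $A_1$. If $A$ has dimension $5$ then $\dim_kA_1\leq19$. If $A$ is a domain of dimension $6$ then $\dim_kA_1\leq65$.
\end{cor}
\begin{proof}
We have $b_{m-1}=b_1=d$, so Proposition \ref{linear} applies.
\end{proof}

\subsection{Towards a bound in every homological degree}

We do not know whether, for each $n$, all algebras of subexponential growth with $d$ large satisfy $b_n\geq c_nd^n$ for some $c_n>0$. This would bound $d$ for regular algebras of every dimension. By the following variant of Theorem \ref{main}, in a family of counterexamples the degrees occurring in $F_1,\dots,F_{n-1}$ would have to tend to infinity with $d$.

\begin{pro}\label{bounded}
Let $A$ have subexponential growth, let $n\geq2$ and $D\geq1$, and assume that $b_{ij}=0$ whenever $i<n$ and $j>D$. If $d>2D$ then
\begin{equation*}
b_n\geq\frac1{2\cdot6^D}\left(\frac d{2D}\right)^n\ .
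\end{equation*}
\end{pro}
\begin{proof}
Now $E_{n-1}=1-dt+\cdots$ is itself a polynomial of degree at most $D$. As in Step 1 of the proof of Theorem \ref{main}, it has a complex zero of absolute value $r\leq D/d$. Lemma \ref{euler} gives $HE_{n-1}-1\ll HB_n$, and evaluation at this zero shows that $1\leq H(r)B_n(r)$. By \eqref{sandwich}, for $D/d\leq t\leq2D/d<1$ we obtain
\begin{equation*}
|E_{n-1}(t)|\leq\frac1{H(t)}+B_n(t)\leq B_n(r)+B_n(t)\leq2b_n\left(\frac{2D}d\right)^n\ .
\end{equation*}
Since $E_{n-1}(0)=1$, the claim follows from Lemma \ref{cheb} $b)$.
\end{proof}

\end{document}
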